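\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\O{\mathcal{O}}
\def\Lie{\mathcal{L}}
\def\div{\mathrm{div}}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}

\begin{document}

\title[Anosov flows on links of singularities]{Links of non log canonical
Gorenstein surface singularities carry Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The link of a normal complex surface singularity is a closed 3-manifold with
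a canonical contact structure. We determine when this contact structure
supports an Anosov flow: \emph{it does if and only if its Euler class vanishes
and the fundamental group has exponential growth}. In particular, \emph{the
link of a Gorenstein singular point carries an Anosov flow if and only if the
point is neither Kleinian nor simple elliptic}. This applies to all isolated
hypersurface singularities in $\C^3$, and extends classical results on weighted
homogeneous singularities and cusps. For a Gorenstein singularity which is not
log canonical, the flow is the Hamiltonian flow of a plurisubharmonic function
with respect to the real part of a holomorphic 2-form. Up to orbit equivalence
it is a contact flow, and it depends only on the singularity.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,0)$ be a germ of normal complex surface. Its \emph{link} $L$ is the
intersection of $X$ with a small sphere centered at $0$. The complex lines
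tangent to $L$ form its \emph{canonical contact structure} $\xi$, and the
contact structures obtained in this way are called \emph{Milnor fillable}.
One says that $(X,0)$ is \emph{Gorenstein} when $X \setminus 0$ carries a
holomorphic 2-form without zeros, as happens for hypersurfaces and complete
intersections. One says that it is \emph{numerically Gorenstein} when the
canonical bundle of $X \setminus 0$ has a continuous section without zeros.

It is a long-standing problem \emph{to decide which closed 3-manifolds carry
an Anosov flow}. This problem has a contact version. Mitsumatsu \cite{Mit 95}
and Eliashberg and Thurston \cite{ET 98} showed that an Anosov flow with
orientable invariant bundles is directed by the intersection of two transverse
contact structures of opposite signs. These are said to \emph{support} the
flow, and one wants \emph{to decide which contact structures support an Anosov
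flow}. Two conditions are necessary: the Euler class must vanish, and the
fundamental group must have exponential growth \cite{PT 72}. Barthelm\'e
\cite{Bt 25} discusses this problem, and points out that the known necessary
conditions are a priori far from being sufficient.

For links of singularities, the classical examples are geometric manifolds.
By work of Milnor \cite{Mi 75}, Dolgachev \cite{Dol 83} and Neumann
\cite{Neu 83}, the link of a weighted homogeneous Gorenstein singular point
which is neither Kleinian nor simple elliptic is a quotient of
$\widetilde{SL}_2(\R)$, so it carries a lift of a geodesic flow. The link of a
cusp singularity carries the suspension of a hyperbolic automorphism of the
torus, which is supported by $\xi$ (see Kasuya \cite{Ka 14}).

A general link is a graph manifold with many Seifert pieces. N\'emethi
\cite{Nem 17} proved that it has a coorientable taut foliation exactly when the
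singularity is not rational. Anosov flows are much more constrained than taut
foliations, as Ghys' classification \cite{G 84} shows already for circle
bundles. Handel and Thurston \cite{HT 80} built Anosov flows on graph manifolds
by gluing pieces of geodesic flows, and Foulon and Hasselblatt \cite{FH 13} gave
a contact version of their surgery. Barbot \cite{Bb 96} proved that a
generalization of this construction accounts for all $\R$-covered Anosov flows
on non-geometric graph manifolds. For recent constructions and finiteness
results, see \cite{PS 26} and \cite{BP 26}. These works describe flows in terms
of gluing data. As far as we know, it had not been decided whether the link of
an arbitrary hypersurface singularity admits such data, nor which Milnor
fillable structures support Anosov flows.

We solve the contact problem for all Milnor fillable structures
(Theorem \ref{class}):

\smallskip
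\emph{The canonical contact structure of a normal surface singularity supports
an Anosov flow if and only if its Euler class vanishes and the fundamental
group of the link has exponential growth. This happens exactly when the
singularity is numerically Gorenstein and is not smooth, Kleinian or simple
elliptic.}
\smallskip

This also solves the existence problem for the links of all numerically
Gorenstein singularities. For instance, \emph{apart from $S^3$ and the
Poincar\'e sphere, every singularity link which is an integral homology sphere
carries a contact Anosov flow} (Corollary \ref{zhs}).

A theorem of Popescu-Pampu \cite{PP 11} reduces these topological statements to
the case of Gorenstein singularities. For those we prove more
(Theorem \ref{main}):

\smallskip
\emph{Let $(X,0)$ be Gorenstein and not log canonical, and let $\Omega$ be a
holomorphic 2-form without zeros on $X \setminus 0$. Then $0$ has a basis of
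strictly pseudoconvex neighborhoods on whose boundaries the characteristic flow
of $\Re \Omega$ is Anosov. Up to orbit equivalence, this flow is contact and
depends only on $(X,0)$.}
\smallskip

For a hypersurface $f=0$ in $\C^3$, the flow is given by the real polynomial
differential equation $\dot z = \nabla f \times \nabla \rho$, where $\rho$ is a
suitable sum of squares of moduli of polynomials. In Example \ref{exa} one may
take $\rho = |z|^2$.

The proof rests on three facts:

$\bullet$ The characteristic direction of $\Re \Omega$ on a real hypersurface
is a complex tangent direction. Strict pseudoconvexity forces the complex
tangent planes to turn monotonically along the flow.

$\bullet$ A transverse vector field which contracts $\Omega$ gives a second
plane field, which turns in the opposite sense. As the flow preserves a
transverse area, it is then Anosov, \emph{however small the Levi form may be}.

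$\bullet$ On the log canonical model of $X$, the form $\Omega$ is locally
monomial, with poles of order at least $2$ on all exceptional curves. The local
monomial models have contracting vector fields, and these can be patched with
an error which tends to $0$ at the singular point.

Contact Anosov flows are $\R$-covered \cite{Bb 01}, so our flows fall under
Barbot's classification. What is new is that they exist on all these links,
that they are supported by $\xi$, and that they come from the complex
structure.

\medskip

The paper is organized as follows. Section \ref{back} collects the results we
use. Section \ref{crit} gives a criterion for a characteristic flow to be
Anosov, and Section \ref{rad} constructs the vector field needed to apply it.
We prove Theorem \ref{main} in Section \ref{gor} and pass to arbitrary normal
singularities in Section \ref{ext}.

\section{Background} \label{back}

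A \emph{singularity} is a germ $(X,0)$ of normal complex surface, possibly
smooth. The letter $X$ also stands for a contractible Stein representative,
which we shrink when needed. If $(X,0)$ is Gorenstein, a holomorphic 2-form
without zeros on $X \setminus 0$ is called a \emph{generator}. By normality,
two generators differ by a unit of $\O_{X,0}$.

A resolution is \emph{good} if its exceptional divisor has simple normal
crossings. The singularity is \emph{log canonical} if all discrepancies on a
good resolution are $\geq -1$. This depends only on the weighted dual graph.
In the Gorenstein case it means that a generator has at most simple poles on
the resolution. A Gorenstein log canonical singularity is of one of the
following kinds (see \cite[Chapter 4]{KM 98}), each of which is recognized from
the graph:

$\bullet$ \emph{smooth} or \emph{Kleinian}, in which case $\pi_1(L)$ is finite;

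$\bullet$ \emph{simple elliptic}, in which case $L$ is a circle bundle over a
torus and $\pi_1(L)$ is nilpotent;

$\bullet$ a \emph{cusp}, in which case $L$ is a torus bundle over a circle with
hyperbolic monodromy.

\medskip

The first part of the next theorem goes back to Varchenko. Both parts may be
found in the paper \cite{CNP 06} of Caubel, N\'emethi and Popescu-Pampu.

\begin{theorem} \label{cnp}
Let $(f_1, \dots, f_N) : (X,0) \to (\C^N,0)$ be a finite holomorphic map which
is an immersion outside $0$. For small $\varepsilon >0$, the level
$\sum |f_j|^2 = \varepsilon$, endowed with its complex tangencies, is
contactomorphic to $(L, \xi)$. Moreover, two singularities with the same
weighted dual graph have contactomorphic links.
\end{theorem}

Along $L$, the complex tangent bundle of $X$ is the sum of $\xi$ and of a
trivial line bundle. Hence \emph{$(X,0)$ is numerically Gorenstein if and only
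if the Euler class $e(\xi) \in H^2(L, \Z)$ vanishes}. We will use the following
result of Popescu-Pampu \cite[Theorem 4.1]{PP 11}:

\begin{theorem} \label{real}
The weighted dual graph of the minimal good resolution of a numerically
Gorenstein singularity is also that of some Gorenstein singularity.
\end{theorem}

We will work on the \emph{log canonical model} of $X$. Its properties are
standard.

\begin{proposition} \label{model}
Let $(X,0)$ be Gorenstein and not log canonical, with generator $\Omega$. There
is a proper modification $\pi : Y \to X$, with $Y$ normal, which is an
isomorphism over $X \setminus 0$, such that $E := \pi^{-1}(0)$ is a curve and:
\begin{enumerate}
\item $\div(\pi^* \Omega) = -A - E$, where $A$ is supported on $E$, has a
positive integral coefficient on every component of $E$, and $-A$ is
$\Q$-Cartier and $\pi$-ample;

\item each point of $E$ has a neighborhood $B/G$, where $B$ is a neighborhood
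of the origin in $\C^2$ and $G$ is a finite group fixing the origin and acting
freely elsewhere. In suitable coordinates $(u,v)$ centered at the origin, the
preimage of $E$ in $B$ is $u=0$ or $uv=0$.
\end{enumerate}
\end{proposition}

\noindent{\bf Proof.}
Isolated singularities are algebraic. By \cite[Theorem 1.1]{OX 12}, there is a
projective birational morphism $\pi: Y \to X$, with reduced exceptional divisor
$E$, such that $(Y,E)$ is log canonical and $K_Y + E$ is $\pi$-ample. The
divisor $-A := \div(\pi^* \Omega) + E$ is exceptional and $\pi$-ample. By the
negativity lemma \cite[Lemma 3.39]{KM 98}, $A$ has a positive coefficient on
each component of $E$. Thus $\Omega$ has a pole along each of them, so $E$ lies
over $0$. It is not empty, because $X$ is not log canonical.

Removing the boundary $E$ strictly increases all discrepancies over a point of
$E$. Therefore $Y$ is log terminal at that point, so it is a quotient $B/G$ as
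stated \cite[Propositions 4.11 and 4.18]{KM 98}. The preimage of $E$ forms a log
canonical pair with $B$ \cite[Proposition 5.20]{KM 98}, so it is smooth or has
an ordinary node.
\hfill $\Box$

\medskip

We call $(u,v)$ \emph{adapted coordinates}, and we call the point of $E$
\emph{simple} or \emph{double} according to the two cases. We write $a$ and $b$
for the coefficients of $A$ along $u=0$ and $v=0$, with $b := 0$ at a simple
point. Local computations are always made on $B$. In particular, a function on
$Y$ is called smooth if it is smooth on each $B$.

\begin{definition} \label{adapt}
A smooth strictly plurisubharmonic function $\rho : X \setminus 0 \to \R_{>0}$
is {\bf adapted} if there is a real number $k >0$ such that, in adapted
coordinates at any point of $E$, the function $\rho / |u^a v^b|^{2k}$ extends to
a smooth positive function.
\end{definition}

\begin{lemma} \label{exist}
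There is an adapted function $\rho = \sum |f_j|^2$, with $(f_1, \dots, f_N)$ as
in Theorem \ref{cnp}.
\end{lemma}

\noindent{\bf Proof.}
Choose an integer $k>0$ such that $\O_Y(-kA)$ is invertible and generated by
finitely many global sections $g_i$. These are functions on $X$ whose only
common zero is $0$. Let $z_l$ be the coordinates of an embedding of $X$, and
take as $f_j$ all the functions $g_i$ and $z_l g_i$. Where $g_i \neq 0$, one
recovers the $z_l$ as quotients, so the $f_j$ define an immersion outside $0$.
In adapted coordinates, the functions $f_j/(u^a v^b)^k$ are holomorphic and have
no common zero.
\hfill $\Box$

\medskip

We turn to flows. A vector field $H$ without zeros on a closed 3-manifold $L$
is \emph{Anosov} if its flow preserves a continuous splitting
$TL = \R H \oplus E^s \oplus E^u$ and contracts $E^s$ in positive time and $E^u$
in negative time, at a uniform exponential rate. It is \emph{contact} if it is
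the Reeb field of a contact form. Two flows are \emph{orbit equivalent} if some
homeomorphism sends the oriented orbits of one to those of the other.

\begin{definition}
A contact structure $\xi$ {\bf supports} the Anosov field $H$ if there is a
contact structure $\xi'$, transverse to $\xi$ and inducing the opposite
orientation, such that $\xi \cap \xi' = \R H$.
\end{definition}

We will use the following facts.

$\bullet$ The field $H$ is Anosov as soon as the linear flow induced on
$TL/\R H$ is uniformly hyperbolic (Doering \cite[Proposition 1.1]{Doe 87}).

$\bullet$ A positive smooth multiple of an Anosov field is Anosov. In a
connected smooth family of Anosov flows, all members are orbit equivalent
(structural stability, see \cite{FiH 19}).

$\bullet$ If $L$ carries an Anosov flow, then $\pi_1(L)$ has exponential growth
(Margulis, Plante and Thurston, see \cite{PT 72}).

\section{A criterion of hyperbolicity on pseudoconvex hypersurfaces}
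\label{crit}

In this section $U$ is any complex surface, with complex structure $J$ and with
a holomorphic 2-form $\Omega$ without zeros. All vector fields are real, and
$\Omega(JV,W) = i \, \Omega(V,W)$. The form $\omega := \Re \Omega$ is
symplectic.

Let $\varphi : U \to \R$ be a smooth function without critical points. Put
$\theta := - d\varphi \circ J$, so that
$2 \partial \varphi = d \varphi + i \theta$. Define the vector field $H$ by:
\begin{equation} \label{ham}
   \iota_H \Omega = 2 \partial \varphi .
\end{equation}
Then $\iota_H \omega = d\varphi$, so $H$ is the Hamiltonian field of $\varphi$
and preserves $\omega$. On a level of $\varphi$ it spans the kernel of the
restriction of $\omega$, that is, it directs the \emph{characteristic flow}.
As $\partial \varphi(H) = 0$, the complex tangent plane $\xi$ of the level is
spanned by $H$ and $JH$.

Let $R$ be a vector field such that:
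\begin{equation} \label{norm}
   2 \partial \varphi (R) = 1,
\end{equation}
and put $T := JR$. Then $d\varphi(T) = 0$ and $\theta(T) = 1$, so $(H, JH, T)$
is a frame of each level. By (\ref{ham}):
\begin{equation} \label{values}
   \Omega(H,R) = 1, \qquad \Omega(H,T) = i, \qquad \Omega(JH,T) = -1.
\end{equation}

The next proof uses a monotone quadratic form, a method due to Lewowicz
\cite{L 83}. Its meaning in terms of two contact structures is the one found in
\cite{Mit 95} and \cite{ET 98}.

\begin{proposition} \label{hyp}
Let $L$ be a compact level of $\varphi$ on which both functions
$$ \kappa := d\theta(H, JH), \qquad \mu := - \Im (\Lie_R \Omega)(H,T) $$
are positive. Then $H$ is Anosov on $L$, its stable and unstable bundles are
orientable, and it is supported by $\xi$.
\end{proposition}

\noindent{\bf Proof.}
We show first that, for some function $p$ on $L$, one has modulo $H$:
\begin{equation} \label{brack}
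   [H, JH] \equiv p \, JH - \kappa \, T, \qquad
   [H, T] \equiv - \mu \, JH - p \, T.
\end{equation}
The coefficient of $T$ in $[H,JH]$ is $\theta([H,JH]) = - d\theta(H,JH)$. This
gives the first formula and defines $p$. Write
$[H,T] \equiv \alpha \, JH + \beta \, T$. Differentiating $\omega(T,JH) = 1$
along $H$, which preserves $\omega$, we get $\beta + p = 0$. As $\Omega$ is
closed:
$$ \Lie_T \Omega = d (\iota_{JR} \Omega) = i \, d(\iota_R \Omega)
   = i \, \Lie_R \Omega .$$
Hence $(\Lie_T \omega)(H,T) = \mu$. On the other hand $\omega(H,T)$ vanishes
identically, so $(\Lie_T \omega)(H,T) = \omega([H,T],T) = - \alpha$. This
proves (\ref{brack}).

Let $V(t) = x(t) \, JH + y(t) \, T$ be a vector of $TL/ \R H$ transported by the
flow. By (\ref{brack}):
\begin{equation} \label{ode}
   \dot x = - p x + \mu y, \qquad \dot y = \kappa x + p y .
\end{equation}
Put $Q := xy$ and $|V|^2 := x^2 + y^2$, and let $c>0$ be a lower bound for
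$\kappa$ and $\mu$ on $L$. Then:
\begin{equation} \label{mono}
   \dot Q = \kappa x^2 + \mu y^2 \geq c \, |V|^2 \geq 2c \, |Q|.
\end{equation}

Fix a point of $L$. For $t \geq 0$, the unit vectors $V$ at this point with
$Q(V(-t)) \geq 0$ form a non-empty compact set, which decreases with $t$. Take
$V$ in the intersection of these sets. As $Q$ is strictly increasing, it is
positive along the whole orbit of $V$. By (\ref{mono}), for $t \leq 0$:
$$ c \int_{t-1}^{t} |V(s)|^2 ds \leq Q(V(t)) \leq e^{2ct} Q(V(0)). $$
The coefficients of (\ref{ode}) are bounded, so $|V(t)| \leq C e^{ct}$ for
$t \leq 0$, with $C$ independent of the point. Reversing time, we find a unit
vector with $Q<0$ and $|V(t)| \leq C e^{-ct}$ for $t \geq 0$.

The flow preserves the area form $dx \wedge dy$. Therefore the vectors which
tend to $0$ in negative time form exactly one line, and so do those which tend
to $0$ in positive time. These two line fields are invariant and transverse.
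They are continuous, because the uniform estimates pass to limits. Hence the
flow on $TL/\R H$ is uniformly hyperbolic and $H$ is Anosov. Both line fields
are oriented by the condition $x > 0$.

Finally, let $\xi'$ be spanned by $H$ and $T$. It is transverse to $\xi$ and
meets it along $\R H$. By (\ref{brack}), the triples $(H, JH, [H,JH])$ and
$(H, T, [H,T])$ have determinants $-\kappa$ and $\mu$ in the frame $(H,JH,T)$.
So $\xi$ and $\xi'$ are contact structures which induce opposite orientations.
\hfill $\Box$

\begin{remark}
The inequality $\kappa >0$ expresses strict pseudoconvexity, and $\mu = 1$ when
$\Lie_R \Omega = - \Omega$. Take for $U$ the complement of the zero section in
the cotangent bundle of a compact Riemann surface with a conformal metric, for
$\varphi$ minus the logarithm of the norm, and for $-R$ the Euler field of the
fibers. Then the proposition is the classical fact that geodesic flows in
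negative curvature are Anosov.
\end{remark}

\section{Construction of radial vector fields} \label{rad}

Let now $(X,0)$ be Gorenstein and not log canonical. Fix a generator $\Omega$
and an adapted function $\rho$, and put $\varphi := (2k)^{-1} \log \rho$. We
identify $X \setminus 0$ with $Y \setminus E$. Our aim is to find a vector field
$R$ which satisfies (\ref{norm}) and for which $\Lie_R \Omega$ is close to
$-\Omega$.

Given adapted coordinates at $y \in E$, set:
$$ (w_1, w_2) := \left\{ \begin{array}{ll}
     (\log u, \, v) & \mbox{if $y$ is simple,} \\
     (\log u, \, \log v) & \mbox{if $y$ is double.}
   \end{array} \right. $$
The forms $dw_1, dw_2$ are a basis of the holomorphic 1-forms with logarithmic
poles along $E$. By Proposition \ref{model} and Definition \ref{adapt}:
\begin{equation} \label{loc}
   \Omega = e^{-a w_1 - b w_2 + h} \, dw_1 \wedge dw_2, \qquad
   \varphi = \Re (a w_1 + b w_2) + \psi,
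\end{equation}
where $h(u,v)$ is holomorphic and $\psi(u,v)$ is smooth, across $E$ as well.

Choose a Riemannian metric $g$ on $Y \setminus E$ whose matrix in each coframe
$(\Re dw_j, \Im dw_j)_{j=1,2}$ extends smoothly across $E$ and stays positive
definite there. One gets such a metric by averaging local ones over the groups
$G$ and using a partition of unity. \emph{From now on, tensors are measured with
$g$}. Thus $|\Omega|$ is comparable to $e^{-\varphi}$. Smooth functions of
$(u,v)$ have bounded differentials, and $|du| = O(|u|)$. At a double point one
also has $|dv| = O(|v|)$.

For a vector field $R$ defined outside $E$, put $r_j := dw_j(R)$. These are
complex valued functions.

\begin{definition}
The vector field $R$ is {\bf radial at} $y \in E$ if, as one tends to $y$, the
functions $r_1, r_2$ stay bounded,
$$ dr_1 \to 0, \qquad dr_2 \to 0, \qquad a r_1 + b r_2 \to 1, $$
and moreover $r_2 \to 0$ in the case where $y$ is simple.
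\end{definition}

\begin{lemma} \label{kill}
If $R$ is radial at $y$ and $F$ is a smooth function of $(u,v)$, then the
function $\partial F(R)$ and its differential tend to $0$ at $y$. The property
of being radial at $y$ does not depend on the adapted coordinates.
\end{lemma}

\noindent{\bf Proof.}
At a double point, $\partial F(R) = u F_u \, r_1 + v F_v \, r_2$. The functions
$uF_u$ and $vF_v$ tend to $0$ with their differentials, and the $r_j$ are
bounded with their differentials. At a simple point the second term is
$F_v \, r_2$. There $F_v$ is bounded with its differential, while $r_2$ and
$dr_2$ tend to $0$. This proves the first statement.

Let $(u',v')$ be other adapted coordinates. After a possible exchange of the
branches, $u' = u e^{F_1}$. Moreover $v' = v e^{F_2}$ at a double point, and we
put $F_2 := v'$ at a simple one. The functions $F_j$ are holomorphic. We get
$r_1' = r_1 + \partial F_1(R)$, and $r_2'$ is $r_2 + \partial F_2(R)$ in the
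first case and $\partial F_2(R)$ in the second. The second statement follows
from the first.
\hfill $\Box$

\begin{lemma} \label{patch}
On a punctured neighborhood of $0$, there is a smooth vector field $R$ which is
radial at every point of $E$ and satisfies $2 \partial \varphi(R) = 1$.
\end{lemma}

\noindent{\bf Proof.}
We begin with local solutions.

$\bullet$ \emph{Near a simple point}, take $(r_1, r_2) := (1/a, 0)$. This field
is radial at all the points of $E$ in the chart.

$\bullet$ \emph{Near a double point}, put $x_1 := \log |u|$ and
$x_2 := \log |v|$. We may assume that both are negative. Take:
$$ r_j := \frac{x_j}{a x_1 + b x_2}, \qquad j = 1,2. $$
\emph{As $a$ and $b$ are both positive}, these functions are bounded and
$a x_1 + b x_2 \to - \infty$ at every point of $uv=0$. One has
$a r_1 + b r_2 = 1$ and $|dr_j| = O(|a x_1 + b x_2|^{-1})$. So the field is
radial at the origin. At a point $(0, v_0)$ with $v_0 \neq 0$, use the adapted
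coordinates $(u, \log (v/v_0))$. They give the same functions $r_j$, and
$(r_1, r_2) \to (1/a, 0)$. So the field is radial there, and likewise along the
other branch.

\medskip

The group $G$ of a chart preserves $A$. By Lemma \ref{kill}, it sends radial
fields to radial fields, and the average of these is again radial. Thus we get
local solutions on $Y$. Patch finitely many of them by a smooth partition of
unity $(\chi_l)$ which is locally constant near each double point, and call the
result $R_0$. It is clearly radial at the double points. At a simple point, the
components $r^{(l)}$ of all the local solutions have the same limit $(1/a,0)$.
As $\sum_l d\chi_l = 0$, we get $\sum_l r^{(l)} d\chi_l \to 0$, so $R_0$ is
radial there too.

By (\ref{loc}) and Lemma \ref{kill}, the function
$$ q := 2 \partial \varphi(R_0) = a r_1 + b r_2 + 2 \partial \psi (R_0) $$
satisfies $q \to 1$ and $dq \to 0$ at each point of $E$. Hence the field
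$R := q^{-1} R_0$, where complex numbers act through $J$, has the required
properties.
\hfill $\Box$

\begin{proposition} \label{estim}
Let $R$ be given by Lemma \ref{patch} and $H$ by (\ref{ham}). Then, uniformly
as $\varphi \to - \infty$:
$$ |R| + |JR| = O(1), \qquad |H| = O(e^{\varphi}), $$
$$ |\Lie_R \Omega + \Omega| = o(e^{-\varphi}), \qquad |\Lie_R \, g| = o(1). $$
\end{proposition}

\noindent{\bf Proof.}
As $E$ is compact, it is enough to check the estimates as one tends to a given
point of $E$. The first one holds because the $r_j$ are bounded. By
(\ref{loc}), $\partial \varphi$ is bounded and $|\Omega|$ is comparable to
$e^{-\varphi}$, which gives the second one. Next:
$$ \Lie_R \Omega = (\partial h(R) - a r_1 - b r_2) \, \Omega
   + e^{-a w_1 - b w_2 + h} (dr_1 \wedge dw_2 + dw_1 \wedge dr_2), $$
so the third estimate follows from Lemma \ref{kill}. Finally, in the real
coordinates $\Re w_j, \Im w_j$, each coefficient of $\Lie_R \, g$ is the sum of
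the derivative along $R$ of a coefficient of $g$ and of bounded multiples of
first derivatives of the components of $R$. All these terms tend to $0$, again
by Lemma \ref{kill}.
\hfill $\Box$

\begin{remark} \label{unif}
The metric $g$ and the field $R_0$ depend only on $(Y,A)$. The data $\Omega$ and
$\rho$ enter the estimates only through the functions $h$ and $\psi$ of
(\ref{loc}). So the estimates are uniform when $h$ and $\psi$ depend smoothly on
a parameter in $[0,1]$.
\end{remark}

\section{The Anosov flow of a Gorenstein singularity} \label{gor}

In order to get a contact flow, we need a generator whose real part is exact.

\begin{lemma} \label{exact}
A Gorenstein singularity which is not log canonical has a generator whose real
part is exact on a punctured neighborhood of $0$.
\end{lemma}

\noindent{\bf Proof.}
Let $\Omega$ be any generator. Let $\tilde X \to X$ be a good resolution, $D$
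its exceptional divisor and $D^{\circ}$ the smooth part of $D$. For a loop
$\gamma$ in $D^{\circ}$, denote by $\tau(\gamma) \subset \tilde X \setminus D$
the torus swept out by small normal circles along $\gamma$.

These tori generate $H_2(\tilde X \setminus D, \R)$. Indeed, the intersection
form of $D$ is non-degenerate, so the map
$H_2(\tilde X, \R) \to H_2(\tilde X, \tilde X \setminus D, \R)$ is injective.
Therefore $H_2(\tilde X \setminus D, \R)$ is a quotient of
$H_3(\tilde X, \tilde X \setminus D, \R) \simeq H^1(D, \R)$. This is in turn a
quotient of $H^1_c(D^{\circ}, \R) \simeq H_1(D^{\circ}, \R)$, and the composed
map is $\tau$.

Put $\ell(\gamma) := \int_{\tau(\gamma)} \Re \Omega$. On each component of $D$
there is a meromorphic 1-form $\eta$, holomorphic outside the nodes of $D$ and
having there at most simple poles with real residues, such that:
$$ \Re \Big( 2 \pi i \int_{\gamma} \eta \Big) = \ell(\gamma)
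   \quad \mbox{for all loops } \gamma. $$
To find it, one prescribes first the residues. Their sum is $0$, because the sum
of the small loops around the punctures is a boundary. One then adds a
holomorphic 1-form with suitable real periods.

The small loops on the two branches of a node give the same torus, with opposite
orientations. So the two residues at a node are opposite, and the forms $\eta$
define a section of $\O_D(K_{\tilde X} + D)$. By the Grauert--Riemenschneider
theorem, $H^1(\tilde X, K_{\tilde X}) = 0$. Hence this section is the residue of
a 2-form $\Omega'$ on $\tilde X$ with at most simple poles along $D$. As
$\int_{\tau(\gamma)} \Omega' = 2 \pi i \int_{\gamma} \eta$, the form
$\Re(\Omega - \Omega')$ has no periods, so it is exact.

By normality, $\Omega' = F \Omega$ with $F$ holomorphic on $X$. The form
$\Omega$ has a pole of order at least $2$ on some component of $D$, so
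$F(0) = 0$. Thus $\Omega - \Omega'$ is a generator.
\hfill $\Box$

\medskip

We can now prove the statement of the title.

\begin{theorem} \label{main}
Let $(X,0)$ be a Gorenstein singularity which is not log canonical. Let $\Omega$
be a generator, $\rho$ an adapted function, and $H$ the field (\ref{ham}) for
$\varphi = (2k)^{-1} \log \rho$. For all sufficiently small $\varepsilon >0$,
the level $L_{\varepsilon} := \rho^{-1}(\varepsilon)$ is a closed 3-manifold,
and:
\begin{enumerate}
\item \label{one} $H$ is Anosov on $L_{\varepsilon}$, has orientable stable and
unstable bundles, and is supported by the complex tangencies of
$L_{\varepsilon}$.

\item \label{two} If $\Re \Omega$ is exact, then $H$ is a positive multiple of
the Reeb field of a contact form on $L_{\varepsilon}$.

\item \label{three} The orbit equivalence class of the flow does not depend on
$\Omega$, $\rho$ or $\varepsilon$. It contains a contact Anosov flow on the link
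of $(X,0)$.
\end{enumerate}
\end{theorem}

\noindent{\bf Proof.}
Let $R$ be given by Lemma \ref{patch}. As $d\varphi(R) = 1$ and
$\varphi \to -\infty$ at $0$, the levels close to $0$ are smooth and compact.

\medskip

(\ref{one}) The function $\rho$ is strictly plurisubharmonic and $\varphi$ is an
increasing function of it. So the Levi form of $\varphi$ is positive on the
complex tangencies of the levels, that is, $\kappa >0$. By Proposition
\ref{estim} and (\ref{values}):
$$ (\Lie_R \Omega)(H, JR) = - \Omega(H, JR) + o(1) = -i + o(1). $$
Therefore $\mu = 1 + o(1)$, and Proposition \ref{hyp} applies for small
$\varepsilon$.

\medskip

(\ref{two}) The flow of $R$ identifies a punctured neighborhood
$\{ \varphi \leq t_0 \}$ with the product of a level by $(- \infty, t_0]$. Let
$\lambda$ be a primitive of $\omega = \Re \Omega$ on it. Subtracting the
differential of a function, found by integration along the orbits of $R$, we may
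assume that $\lambda(R) = 0$. Then $\Lie_R \lambda = \iota_R \omega$. Consider:
$$ \sigma := \lambda + \iota_R \omega. $$
By Proposition \ref{estim}:
$$ \Lie_R \sigma = \iota_R (\omega + \Lie_R \omega) = o(e^{- \varphi}). $$
Put $m := e^{\varphi} |\sigma|$. This function is locally Lipschitz. Since
$\Lie_R \, g = o(1)$, its derivative along an orbit of $-R$ satisfies almost
everywhere:
$$ \dot m \leq - m + \delta(\varphi) \, (m + 1), $$
where $\delta$ does not depend on the orbit and tends to $0$ at $- \infty$. As
$m$ is bounded on the level $\varphi = t_0$, it follows that $m \to 0$ uniformly
when $\varphi \to - \infty$. Hence $\sigma(H) = o(1)$, and (\ref{values}) gives:
$$ \lambda(H) = \omega(H,R) + \sigma(H) = 1 + o(1). $$
On $L_{\varepsilon}$, the kernel of $d\lambda = \omega$ is spanned by $H$. So,
for small $\varepsilon$, the form $\lambda$ is a contact form on
$L_{\varepsilon}$, with Reeb field $H/\lambda(H)$.

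\medskip

(\ref{three}) Consider two choices $(\Omega_0, \rho_0)$ and
$(\Omega_1, \rho_1)$. Raising an adapted function to a power $\geq 1$ keeps it
adapted and does not change $\varphi$. So we may assume that $\rho_0$ and
$\rho_1$ have the same exponent $k$. Write $\Omega_1 = e^F \Omega_0$, with
$F \in \O_{X,0}$. For $s \in [0,1]$, the form $e^{sF} \Omega_0$ is a generator
and the function $(1-s) \rho_0 + s \rho_1$ is adapted. By Remark \ref{unif},
there is an $\varepsilon_0 >0$ such that (\ref{one}) holds for all $s$ and all
$\varepsilon \leq \varepsilon_0$. We get a smooth family of closed manifolds
with Anosov flows, parametrized by $[0,1] \times (0, \varepsilon_0]$. By
structural stability, all these flows are orbit equivalent.

For the last assertion, take $\rho$ as in Lemma \ref{exist} and $\Omega$ as in
Lemma \ref{exact}, and apply (\ref{one}) and (\ref{two}).
\hfill $\Box$

\begin{example} \label{exa}
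Let $X$ be the hypersurface $f=0$ in $\C^3$, and let $\Omega$ be the residue of
$dz_1 \wedge dz_2 \wedge dz_3 / f$. Write $\nabla$ for the vector of derivatives
$\partial / \partial z_j$. On each level of $\rho$, the field $H$ is a real
constant multiple of $\nabla f \times \nabla \rho$.

Suppose that $f = f_d + f_{d+1}$, where $f_d$ and $f_{d+1}$ are forms of degrees
$d \geq 4$ and $d+1$, the projective curve $f_d = 0$ has only nodes, and
$f_{d+1}$ does not vanish at them. The blow-up of $X$ at $0$ is smooth, its
exceptional curve $E$ is the nodal curve, and $A = (d-3)E$. So it is the model
of Proposition \ref{model}, and $\rho = |z|^2$ is adapted. Therefore \emph{the
equation
$$ \dot z = \nabla f(z) \times \bar z $$
defines an Anosov flow on the intersection of $X$ with any sufficiently small
round sphere}. This vector field is part of the framing of the link studied by
Seade (see \cite{S 06}). For
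$$ f = z_1 z_2 z_3 (z_1 + z_2 + z_3) + (z_1 + 2 z_2 + 3 z_3)^5, $$
the link consists of four Seifert pieces, glued along the edges of a complete
graph.
\end{example}

\section{Extension to arbitrary normal surface singularities} \label{ext}

We now drop the Gorenstein hypothesis.

\begin{theorem} \label{class}
Let $(L, \xi)$ be the contact link of a normal surface singularity $(X,0)$. The
following conditions are equivalent:
\begin{enumerate}
\item \label{c1} $\xi$ supports an Anosov flow;

\item \label{c2} some Anosov vector field on $L$ is tangent to $\xi$;

\item \label{c3} $e(\xi) = 0$ and $\pi_1(L)$ has exponential growth;

\item \label{c4} $(X,0)$ is numerically Gorenstein and is not smooth, Kleinian
or simple elliptic.
\end{enumerate}
If they hold and $(X,0)$ is not a cusp, then the flow may be chosen to be
contact.
\end{theorem}

\noindent{\bf Proof.}
Clearly (\ref{c1}) implies (\ref{c2}). An Anosov field has no zeros and forces
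exponential growth, so (\ref{c2}) implies (\ref{c3}). The singularities excluded
in (\ref{c4}) have finite or nilpotent local fundamental groups, so (\ref{c3})
implies (\ref{c4}).

Assume (\ref{c4}). By Theorems \ref{real} and \ref{cnp}, we may replace $(X,0)$
by a Gorenstein singularity without changing its graph or its contact link.
There are two cases.

$\bullet$ \emph{The singularity is not log canonical.} Take $\rho$ as in Lemma
\ref{exist} and $\Omega$ as in Lemma \ref{exact}. By Theorem \ref{cnp}, the small
levels of $\rho$ are contactomorphic to $(L, \xi)$. By Theorem \ref{main}, their
complex tangencies support a contact Anosov flow.

$\bullet$ \emph{The singularity is log canonical.} Then it is a cusp. In this
case it is known that $\xi$ is the positive contact structure supporting the
suspension Anosov flow of the torus bundle $L$ (see \cite{Ka 14}).
\hfill $\Box$

\begin{corollary}
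The link of a numerically Gorenstein singularity, for instance of an isolated
hypersurface or complete intersection surface singularity, carries an Anosov
flow if and only if the singularity is not smooth, Kleinian or simple elliptic.
\end{corollary}

\noindent{\bf Proof.}
Here $e(\xi) = 0$. So the existence of any Anosov flow implies condition
(\ref{c3}) of Theorem \ref{class}.
\hfill $\Box$

\begin{corollary} \label{zhs}
Let $L$ be a singularity link which is an integral homology sphere, other than
$S^3$ and the Poincar\'e sphere. Then $L$ carries a contact Anosov flow.
\end{corollary}

\noindent{\bf Proof.}
As $H^2(L, \Z) = 0$, the singularity is numerically Gorenstein. As $b_1(L) = 0$,
it is neither a cusp nor simple elliptic. The only Kleinian link which is a
homology sphere is the Poincar\'e sphere. Theorem \ref{class} applies.
\hfill $\Box$

\medskip

For any singularity, the class $e(\xi)$ has finite order $r$, equal to the least
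common denominator of the discrepancies. This number has a dynamical meaning.

\begin{corollary}
Suppose that $\pi_1(L)$ has exponential growth. Then $r$ is the smallest degree
of a connected finite cover of $L$ on which the pull-back of $\xi$ supports an
Anosov flow.
\end{corollary}

\noindent{\bf Proof.}
By the Grauert--Remmert extension theorem, such a cover $L' \to L$ comes from a
finite morphism $(X',0) \to (X,0)$ of normal germs, unramified outside $0$. By
Theorem \ref{cnp}, the pull-back of $\xi$ is the canonical contact structure of
$(X',0)$. The group $\pi_1(L')$ has exponential growth. So, by Theorem
\ref{class}, this pull-back supports an Anosov flow if and only if $e(\xi)$
vanishes on $L'$. In that case, the transfer shows that $r$ divides the degree.

Conversely, $e(\xi)$ is the image under the Bockstein map of a class in
$H^1(L, \Z/r\Z)$. The kernel of this class defines a cover of degree at most
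$r$, on which $e(\xi)$ vanishes.
\hfill $\Box$

\medskip

We have not decided which links with $e(\xi) \neq 0$ carry Anosov flows; by
Theorem \ref{class}, such flows cannot be tangent to $\xi$. Nor do we know for
which embeddings of a Gorenstein singularity one may use round spheres in
Theorem \ref{main}, as in Example \ref{exa}.

\end{document}
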